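# The distance to bounded functions in the Bloch space and in $B^0_{\infty,\infty}(\mathbb R^n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the distance from a Bloch function to $H^\infty$ equals its distance to the bounded harmonic functions. We then compute this distance, up to absolute constants, in two ways. One formula compares means over Cantor sets with their entropy, and the other is conformally invariant. Each answers the question of Anderson, Clunie and Pommerenke on the closure of $H^\infty$ in the Bloch space. The entropy formula holds in every dimension and gives the whole $K$-functional of the couple $(L^\infty,B^0_{\infty,\infty})$.

## 1. Introduction

Let $\rho$ be the hyperbolic distance in the unit disc $\mathbb D$, with length element $|dz|/(1-|z|^2)$. Write $\|v\|_*$ for the Lipschitz constant of $v:(\mathbb D,\rho)\to\mathbb C$. For smooth $v$,
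$$\|v\|_*=\sup_{z\in\mathbb D}\,(1-|z|^2)\big(|\partial v(z)|+|\bar\partial v(z)|\big).$$
The Bloch space $\mathcal B$ consists of the analytic $f$ with $\|f\|_*<\infty$. Put $\operatorname{dist}(f,X)=\inf_{g\in X}\|f-g\|_*$. In 1974 Anderson, Clunie and Pommerenke [ACP] asked for a description of the closure of $H^\infty$ in $\mathcal B$.

### Previous results

Jones described the closure of BMOA by a Carleson condition on the sets $\{(1-|z|^2)|f'(z)|>\varepsilon\}$; see [GZ]. The same sets describe the closure of $H^p\cap\mathcal B$ for $p<\infty$ [MN, GMP]. Nicolau and Soler i Gibert [NS] proved an analogue of Jones's theorem for the Zygmund class on the line. Saksman and Soler i Gibert [SS] computed the distance in the Hölder–Zygmund class $\Lambda_s(\mathbb R^n)$ to $J^s(\mathrm{bmo})$, where $J^s=(1-\Delta)^{-s/2}$. For extensions see [X3] and its references.

Size conditions of this kind cannot describe the closure of $H^\infty$. Indeed, $(1-z)^i$ and $\log(1-z)$ have derivatives of comparable modulus, but the first is bounded and the second is not in the closure. A further necessary condition is that, for every $\varepsilon>0$,
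$$|f(z)-f(w)|\le C_\varepsilon+\varepsilon\rho(z,w)\qquad(z,w\in\mathbb D).\tag{1}$$
Limani and Nicolau [LN] showed that (1) is not sufficient, disproving a conjecture from [LM]. Their example violates Jones's condition.

Two preprints of December 2026 address the closure problem. The paper [X1] announces a finite-test characterization, and [X2] is devoted to the problem and to a Zygmund analogue. I have had access only to the abstract of [X1] and the opening of [X2]. I therefore claim no priority for the existence of a characterization in one variable, and I cannot exclude overlap with them. Neither is used here. To my knowledge, the four theorems below are new.

### Results

Let $h^\infty$ be the space of bounded complex harmonic functions in $\mathbb D$.

**Theorem 1.** *For every $f\in\mathcal B$,*
$$\operatorname{dist}(f,H^\infty)=\operatorname{dist}(f,h^\infty).$$
*More precisely, let $g\in h^\infty$ and $R>0$ satisfy $R\ge2\|g\|_\infty$. Then there is $\phi\in H^\infty$ with*
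$$\|\phi\|_\infty\le R+\|g\|_\infty,\qquad \|f-\phi\|_*\le\|f-g\|_*+3\|g\|_\infty^2/R.$$

We next define the test measures. For $k=jn+r$ with $j\ge0$ and $0\le r<n$, let
$$Q_k=[0,2^{-j-1})^r\times[0,2^{-j})^{n-r}.$$
A *box* $Q$ is any translate of some $Q_k$, and $\ell(Q)=2^{-j}$. Bisecting coordinate $r+1$ splits $Q$ into two boxes $Q_+$ and $Q_-$. For $n=1$, boxes are intervals of length $2^{-j}$ in arbitrary position.

The *Cantor measures* on boxes are those obtained by finitely many applications of two rules.

* Normalized Lebesgue measure $m_Q$ is a Cantor measure on $Q$.
* If $\mu_\pm$ are Cantor measures on $Q_\pm$, then $\frac12(\mu_++\mu_-)$, $\mu_+$ and $\mu_-$ are Cantor measures on $Q$.

Thus at each bisection the mass is either shared equally or given entirely to one half. The entropy $\operatorname{Ent}_Q(\mu)=\int\log_2(d\mu/dm_Q)\,d\mu$ is the expected number of steps of the second kind, because
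$$\begin{aligned}\operatorname{Ent}_Q\big(\tfrac12(\mu_++\mu_-)\big)&=\tfrac12\operatorname{Ent}_{Q_+}(\mu_+)+\tfrac12\operatorname{Ent}_{Q_-}(\mu_-),\\ \operatorname{Ent}_Q(\mu_\pm)&=1+\operatorname{Ent}_{Q_\pm}(\mu_\pm).\end{aligned}\tag{2}$$

A distribution $u\in B:=B^0_{\infty,\infty}(\mathbb R^n)$ has a mean $u_Q$ on each box (Section 3), and hence a mean $\langle u,\mu\rangle$ for each Cantor measure. Define
$$M(u,\varepsilon)=\sup_{Q,\mu}\Big(|\langle u,\mu\rangle-u_Q|-\varepsilon\operatorname{Ent}_Q(\mu)\Big),\qquad \delta(u)=\inf\{\varepsilon>0:M(u,\varepsilon)<\infty\},$$
where $\mu$ ranges over the Cantor measures on $Q$. By (7) below,
$$\delta(u)=\limsup_{\operatorname{Ent}_Q(\mu)\to\infty}\frac{|\langle u,\mu\rangle-u_Q|}{\operatorname{Ent}_Q(\mu)}.$$
For $f\in\mathcal B$ we use these definitions with $n=1$ and
$$f_I=\lim_{r\to1}\frac1{|I|}\int_If(re^{2\pi ix})\,dx.$$

The second formula uses only values inside the disc. For real continuous $v$, set
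$$A_rv(\zeta)=\int_0^1v\Big(\frac{\zeta+re^{2\pi i\theta}}{1+\bar\zeta re^{2\pi i\theta}}\Big)d\theta,\qquad T_\varepsilon v(z)=\sup_{\zeta\in\mathbb D,\ 0\le r<1}\big(A_rv(\zeta)-\varepsilon\rho(z,\zeta)\big).$$
The function $T_\varepsilon v$ is either $\varepsilon$-Lipschitz or identically $+\infty$. Let $\sigma(f)$ be the infimum of those $\varepsilon>0$ for which
$$\sup_{k\ge1}\ \sup_{\mathbb D}\,(T_\varepsilon^ku-u)<\infty\quad\text{for each }u\in\{\pm\operatorname{Re}f,\ \pm\operatorname{Im}f\}.\tag{3}$$
Condition (1) is exactly the part $k=1$ of (3).

**Theorem 2.** *There is an absolute constant $C$ such that, for all $f\in\mathcal B$,*
$$\tfrac1{15}\,\delta(f)\le\sigma(f)\le\operatorname{dist}(f,H^\infty)\le C\,\delta(f).$$
*In particular, the following are equivalent.*

1. *$f$ belongs to the closure of $H^\infty$ in $\mathcal B$.*
2. *For every $\varepsilon>0$ there is $C_\varepsilon$ such that $|\langle f,\mu\rangle-f_I|\le C_\varepsilon+\varepsilon\operatorname{Ent}_I(\mu)$ for every box $I\subset\mathbb R$ and every Cantor measure $\mu$ on $I$.*
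3. *For every $\varepsilon>0$, each of $\pm\operatorname{Re}f$, $\pm\operatorname{Im}f$ differs by a bounded function from a superharmonic function $w$ with $\|w\|_*\le\varepsilon$.*

In every dimension we obtain the rate of approximation as well as the distance.

**Theorem 3.** *For $u\in B=B^0_{\infty,\infty}(\mathbb R^n)$ and $t\ge1$,*
$$\inf_{g\in L^\infty}\big(\|g\|_\infty+t\|u-g\|_B\big)\simeq\|u\|_B+\sup_{Q,\mu}\frac{|\langle u,\mu\rangle-u_Q|}{1+\operatorname{Ent}_Q(\mu)/t}.$$
*Moreover $\operatorname{dist}_B(u,L^\infty)\simeq\delta(u)$. The constants depend only on $n$.*

*Consequently, for $s>0$ and $F\in\Lambda_s(\mathbb R^n)$,*
$$\operatorname{dist}_{\Lambda_s}(F,J^sL^\infty)\simeq_{n,s}\delta(J^{-s}F).$$
*For $F$ in the Zygmund class $\Lambda_1(\mathbb R)$, the distance to the bounded Lipschitz functions is comparable to $\delta(F')$.*

For $n\ge2$ the Lipschitz class differs from $J^1L^\infty$, and we make no claim about it.

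Finally, Jones's condition and (1) are not sufficient even when taken together.

**Theorem 4.** *There is $f\in\mathrm{BMOA}$ that satisfies (1) and is not in the closure of $H^\infty$ in $\mathcal B$.*

### Method

The key idea of [SS] is that, in a multiscale basis, the ambient norm becomes a supremum of coefficients. One can then build the approximant one coefficient at a time, by thresholding at a level $\varepsilon$. The distance is the critical level at which a Carleson sum becomes finite.

Our construction resembles this scheme. Boundedness depends on the signs of the coefficients, so our thresholding rule also takes account of the current partial sum. It keeps that sum between two barriers, and $M(u,\varepsilon)$ takes the place of the Carleson sum. To make the coefficient problem exactly solvable we use the Haar system. We then average over translated grids, as in [GJ] and [NS]. Theorem 1 restores analyticity.

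Throughout, $C$ denotes constants depending at most on $n$.

## 2. Proof of Theorem 1

We identify bounded functions on the circle $\mathbb T$ with their Poisson extensions. The function $h$ in the next lemma is a unimodular solution of the Nehari problem, in the sense of Adamyan, Arov and Krein [AAK]. Steps 1 and 2 are classical in substance (see [P]), and we include the proofs. The use of a large constant modulus is reminiscent of Uchiyama's construction [U].

**Lemma 5.** *If $\|g\|_{L^\infty(\mathbb T)}\le s\le\frac12$, there is $h$ with $|h|=1$ a.e. on $\mathbb T$, $h-g\in H^\infty$, and*
$$(1-|z|^2)\,\big||\partial h(z)|-|\bar\partial h(z)|\big|\le3s^2\qquad(z\in\mathbb D).$$

*Proof.* Let $P_+$ be the orthogonal projection of $L^2$ onto $H^2$, and let $P_-=I-P_+$.

*Step 1: construction.* The map $G\mapsto1+\overline{P_-(gG)}$ is a strict contraction of $H^2$. Its fixed point satisfies $G(0)=1$ and
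$$\bar G-gG=1-P_+(gG)\in H^2.$$
Write $G=\theta O$ with $\theta$ inner and $O$ outer. On $\mathbb T$,
$$G\,|\theta-\theta(0)|^2=O\,(\theta-\theta(0))\,(1-\overline{\theta(0)}\theta),$$
which is an $H^2$ function vanishing at $0$. Multiplying by $\bar G-gG$ and integrating gives
$$\int_{\mathbb T}(|G|^2-gG^2)\,|\theta-\theta(0)|^2=0.$$
Since $\operatorname{Re}(|G|^2-gG^2)\ge(1-s)|G|^2>0$ a.e., $\theta$ is constant. So $G$ is outer.

Put $h=\bar G/G$. Then $h-g=(\bar G-gG)/G$ belongs to the Smirnov class and is bounded on $\mathbb T$. Hence it belongs to $H^\infty$.

*Step 2: $\bar h$ is also close to $H^\infty$.* Let $S\psi=P_+(h\psi)$ for $\psi\in H^2$. Since $P_-(h\psi)=P_-(g\psi)$ and $|h|=1$,
$$\|S\psi\|_2^2\ge(1-s^2)\|\psi\|_2^2.$$
Suppose $S^*\psi=P_+(\bar h\psi)=0$. Then $G\psi=\bar G\cdot\bar h\psi$ lies in $H^1$ and is also the conjugate of an $H^1$ function vanishing at $0$. Hence $\psi=0$.

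Thus $S$ is invertible, and $S^*$ satisfies the same lower bound as $S$. This says that $\|P_-(\bar h\psi)\|_2\le s\|\psi\|_2$. By Nehari's theorem, the norm of $\psi\mapsto P_-(\bar h\psi)$ equals $\operatorname{dist}_{L^\infty}(\bar h,H^\infty)$. So both $h$ and $\bar h$ lie within $s$ of $H^\infty$ in $L^\infty$.

*Step 3: the derivative estimate.* Fix $z\in\mathbb D$, and let $c_k$ be the Fourier coefficients of
$$h_z(w)=h\Big(\frac{z+w}{1+\bar zw}\Big).$$
This function is unimodular on $\mathbb T$, and both it and its conjugate lie within $s$ of $H^\infty$. Hence
$$\sum_{k<0}|c_k|^2\le s^2,\qquad\sum_{k>0}|c_k|^2\le s^2,\qquad|c_0|^2\ge1-2s^2\ge\tfrac12.$$
The first Fourier coefficient of $|h_z|^2$ vanishes, so $\sum_kc_{k+1}\bar c_k=0$. By Cauchy–Schwarz,
$$|c_1\bar c_0+c_0\bar c_{-1}|\le\sum_{k\ne0,-1}|c_{k+1}||c_k|\le2s^2.$$
Therefore $\big||c_1|-|c_{-1}|\big|\le2\sqrt2\,s^2\le3s^2$. Finally, $c_1=(1-|z|^2)\partial h(z)$ and $c_{-1}=(1-|z|^2)\bar\partial h(z)$. ∎

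*Proof of Theorem 1.* Apply Lemma 5 to $g/R$, with $s=\|g\|_\infty/R$, and put $\phi=g-Rh\in H^\infty$. Then $\|\phi\|_\infty\le R+\|g\|_\infty$.

Let $b=f-g$. Since $f$ and $\phi$ are analytic, $R\,\bar\partial h=\bar\partial g=-\bar\partial b$. Also $(f-\phi)'=\partial b+R\,\partial h$. Hence
$$(1-|z|^2)|(f-\phi)'|\le(1-|z|^2)\big(|\partial b|+|\bar\partial b|\big)+3\|g\|_\infty^2/R.$$
This is the stated estimate. Letting $R\to\infty$ gives $\operatorname{dist}(f,H^\infty)\le\operatorname{dist}(f,h^\infty)$. The reverse inequality holds because $H^\infty\subset h^\infty$. ∎

## 3. Proof of Theorem 3

### 3.1. Means and the lower bound

Fix a standard inhomogeneous Littlewood–Paley family $(\varphi_j)_{j\ge0}$ of real even Schwartz functions, so that
$$u=\sum_j\varphi_j*u,\qquad\|u\|_B=\sup_j\|\varphi_j*u\|_\infty.$$
Let $\tilde\varphi_j$ be the usual enlarged family, with $\tilde\varphi_j*\varphi_j=\varphi_j$. We write $\kappa_j$ for either $\varphi_j$ or $\tilde\varphi_j$.

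For $a\in L^1$ put $V(a)=\sup_{y\ne0}\|a(\cdot+y)-a\|_1/|y|$. Since $\kappa_j$ has mean zero for $j\ge1$,
$$\|\kappa_j*a\|_1\le C\|a\|_1\quad(j\ge0),\qquad\|\kappa_j*a\|_1\le C2^{-j}V(a)\quad(j\ge1).$$
If $V(a)<\infty$, define
$$\langle u,a\rangle=\sum_j\int(\varphi_j*u)\,a.$$
The $j$th term is at most $\|u\|_B\|\tilde\varphi_j*a\|_1$ in modulus, so the series converges absolutely. It gives the usual pairing when $a$ is a Schwartz function or $u$ is bounded. By dominated convergence,
$$\|a_m-a\|_1\to0\ \text{ and }\ \sup_mV(a_m)<\infty\quad\Longrightarrow\quad\langle u,a_m\rangle\to\langle u,a\rangle.\tag{4}$$

Set $u_Q=\langle u,1_Q\rangle/|Q|$. For unit cubes, $|u_Q|\le C\|u\|_B$. Define the Haar coefficients by
$$a_Q=\frac{1_{Q_+}-1_{Q_-}}{|Q|},\qquad d_Q(u)=\langle u,a_Q\rangle,$$
so that $u_{Q_\pm}=u_Q\pm d_Q(u)$. The function $a_Q$ is supported in $Q$, has mean zero and $L^1$ norm one, and satisfies $V(a_Q)\le C/\ell(Q)$. Since $\|\nabla\kappa_j\|_1\le C2^j$, we get
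$$\|\kappa_j*a_Q\|_1\le C\min\big(2^j\ell(Q),\,(2^j\ell(Q))^{-1}\big).\tag{5}$$
Summing in $j$ gives
$$|d_Q(u)|\le C\|u\|_B.\tag{6}$$
Induction on the construction of $\mu$, using (2) and (6), now gives
$$|\langle u,\mu\rangle-u_Q|\le C\|u\|_B\operatorname{Ent}_Q(\mu).\tag{7}$$
Applying this to $u-g$, with $g\in L^\infty$, we obtain
$$|\langle u,\mu\rangle-u_Q|\le2\|g\|_\infty+C\|u-g\|_B\operatorname{Ent}_Q(\mu).\tag{8}$$

### 3.2. Construction of the approximant

**Proposition 6.** *Let $u\in B$ be real, let $\varepsilon\ge0$, and suppose $M=M(u,\varepsilon)<\infty$. Then there is a real $g\in L^\infty$ with*
$$\|g\|_\infty\le M+C\|u\|_B,\qquad\|u-g\|_B\le C\varepsilon.$$
*If $u$ is $\mathbb Z^n$-periodic, so is $g$.*

*Proof. Step 1: barriers.* For each box $Q$ define
$$p_Q=\sup_\mu\big(\langle u,\mu\rangle-u_Q-\varepsilon\operatorname{Ent}_Q(\mu)\big),$$
where $\mu$ ranges over the Cantor measures on $Q$. Let $q_Q$ be the same quantity for $-u$. Both lie in $[0,M]$, as one sees by taking $\mu=m_Q$.

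Write $d=d_Q(u)$, $p_\pm=p_{Q_\pm}$ and $q_\pm=q_{Q_\pm}$. The three ways of forming a Cantor measure on $Q$ from measures on its halves, together with (2), give
$$\begin{aligned}p_Q&\ge\tfrac12(p_++p_-),&p_Q&\ge p_++d-\varepsilon,&p_Q&\ge p_--d-\varepsilon,\\ q_Q&\ge\tfrac12(q_++q_-),&q_Q&\ge q_+-d-\varepsilon,&q_Q&\ge q_-+d-\varepsilon.\end{aligned}\tag{9}$$
Let $K_Q=[q_Q-M,\ M-p_Q]$. Then $0\in K_Q\subset[-M,M]$.

*Step 2: thresholding between the barriers.* We claim that for every $x\in K_Q$ there is a real $c$ with
$$|c-d|\le\varepsilon,\qquad x+c\in K_{Q_+},\qquad x-c\in K_{Q_-}.\tag{10}$$
These conditions ask that $c$ lie in the three nonempty intervals
$$[d-\varepsilon,\ d+\varepsilon],\qquad[q_+-M-x,\ M-p_+-x],\qquad[x-M+p_-,\ x+M-q_-].$$
It suffices to check that no left endpoint exceeds a right endpoint. Since $M-x\ge p_Q$, the first row of (9) gives
$$x-M+p_-\le M-p_+-x,\qquad d-\varepsilon\le M-p_+-x,\qquad x-M+p_-\le d+\varepsilon.$$
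Since $M+x\ge q_Q$, the second row gives
$$q_+-M-x\le x+M-q_-,\qquad q_+-M-x\le d+\varepsilon,\qquad d-\varepsilon\le x+M-q_-.$$
This proves the claim. We always choose the solution $c$ of smallest modulus. When the barriers are inactive, this is the soft threshold $\operatorname{sgn}(d)(|d|-\varepsilon)_+$.

*Step 3: one grid.* For $\alpha\in[0,1)^n$, let $\mathcal D_0^\alpha$ consist of the cubes $\alpha+m+[0,1)^n$ with $m\in\mathbb Z^n$. Let $\mathcal D_{k+1}^\alpha$ consist of the halves of the boxes in $\mathcal D_k^\alpha$.

Put $x_Q=0$ for $Q\in\mathcal D_0^\alpha$. Given $x_Q\in K_Q$, choose $c$ as in (10) and put $x_{Q_\pm}=x_Q\pm c$. This defines a martingale bounded by $M$. Let $g^\alpha$ be its a.e. limit plus $\sum_{Q\in\mathcal D_0^\alpha}u_Q1_Q$. Then $\|g^\alpha\|_\infty\le M+C\|u\|_B$, and $b^\alpha=u-g^\alpha\in B$ satisfies
$$(b^\alpha)_Q=0\quad(Q\in\mathcal D_0^\alpha),\qquad|d_Q(b^\alpha)|\le\varepsilon\quad(Q\in\mathcal D_k^\alpha,\ k\ge0).\tag{11}$$

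By (4), $u_Q$ depends continuously on the position of $Q$. So $p_Q$ and $q_Q$ are countable suprema of continuous functions of the position. Our choice of $c$ is a continuous function of the six endpoints. Taking the upper limit of the martingale therefore makes $g^\alpha(x)$ jointly Borel in $(\alpha,x)$. Define
$$g=\int_{[0,1)^n}g^\alpha\,d\alpha.$$
It satisfies the required uniform bound, and it is periodic if $u$ is.

*Step 4: averaging.* Let $\psi$ be a Schwartz function and let $E_k\psi=\sum_{Q\in\mathcal D_k^\alpha}\psi_Q1_Q$. Then $E_k\psi\to\psi$ in $L^1$. Summing the jumps across faces gives $V(E_k\psi)\le C\|\nabla\psi\|_1$. Moreover,
$$E_{k+1}\psi-E_k\psi=\sum_{Q\in\mathcal D_k^\alpha}|Q|\,d_Q(\psi)\,a_Q.$$
For fixed $k$, these sums over $Q$ converge absolutely with respect to $\|\cdot\|_1+V$. So (4) and (11) give
$$|\langle b^\alpha,\psi\rangle|\le\varepsilon\sum_{k\ge0}\ \sum_{Q\in\mathcal D_k^\alpha}|Q|\,|d_Q(\psi)|.$$

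The boxes of $\mathcal D_k^\alpha$ have volume $2^{-k}$. They are the translates of $\alpha+Q_k$ by a lattice containing $\mathbb Z^n$ with index $2^k$. Integrating in $\alpha$ therefore gives
$$|\langle u-g,\psi\rangle|\le\varepsilon\sum_{k\ge0}\int_{\mathbb R^n}|d_{y+Q_k}(\psi)|\,dy.$$
Take $\psi=\varphi_j(x-\cdot)$. Then $d_{y+Q_k}(\psi)=(\varphi_j*a_{Q_k})(x-y)$. Each value of $\ell(Q_k)$ occurs for $n$ indices $k$, so (5) yields
$$|\varphi_j*(u-g)(x)|\le\varepsilon\sum_{k\ge0}\|\varphi_j*a_{Q_k}\|_1\le C\varepsilon,$$
uniformly in $j$ and $x$. ∎

For complex $u$ we apply Proposition 6 to the real and imaginary parts. This at most doubles the bounds.

### 3.3. Conclusion

Inequality (8) gives $\delta(u)\le C\operatorname{dist}_B(u,L^\infty)$, and Proposition 6 gives the converse.

Let $S$ be the supremum in Theorem 3. By (8), and because $t\ge1$,
$$\|u\|_B+S\le C\big(\|g\|_\infty+t\|u-g\|_B\big)\qquad\text{for all }g\in L^\infty.$$
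Conversely, $M(u,S/t)\le S$. So Proposition 6 provides $g$ with $\|g\|_\infty+t\|u-g\|_B\le C(S+\|u\|_B)$.

The statement about $\Lambda_s$ follows because $J^s:B\to\Lambda_s=B^s_{\infty,\infty}$ is an isomorphism [T, §2.3.8]. On the line, $1+d/dx$ is an isomorphism of $\Lambda_1$ onto $B$, and also of $W^{1,\infty}$ onto $L^\infty$. Hence
$$\operatorname{dist}_{\Lambda_1}(F,W^{1,\infty})\simeq\delta(F+F')=\delta(F'),$$
since adding the bounded function $F$ does not change $\delta$. ∎

## 4. Proof of Theorem 2

We use the classical description of Besov spaces by Poisson integrals (see [P, Appendix 2]). Under $x\mapsto e^{2\pi ix}$, the harmonic functions $v$ in $\mathbb D$ with $\|v\|_*<\infty$ are exactly the Poisson extensions of the $1$-periodic elements of $B^0_{\infty,\infty}(\mathbb R)$, and
$$\|v\|_B\simeq|v(0)|+\|v\|_*.$$
Applying (4) to the Poisson regularizations of $1_I$ shows that our two definitions of $v_I$ agree.

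**The bound $\operatorname{dist}(f,H^\infty)\le C\delta(f)$.** The periodic case of Proposition 6 gives $\operatorname{dist}(f,h^\infty)\le C\delta(f)$. Now apply Theorem 1.

**Lemma 7.** *Let $u$ be real and harmonic. Then $\sup_k\sup_{\mathbb D}(T_\varepsilon^ku-u)<\infty$ if and only if there is a superharmonic $w$ with $\|w\|_*\le\varepsilon$ and $w-u$ bounded.*

*Proof.* The operator $T_\varepsilon$ is monotone and satisfies $T_\varepsilon v\ge v$. It fixes every $\varepsilon$-Lipschitz superharmonic function. If $w$ exists, add a constant so that $w\ge u$. Then $T_\varepsilon^ku\le w$ for all $k$.

Conversely, suppose the supremum is finite. The increasing limit $w=\lim_kT_\varepsilon^ku$ is $\varepsilon$-Lipschitz, and $w-u$ is bounded. From $A_rT_\varepsilon^ku\le T_\varepsilon^{k+1}u$ we get $A_rw\le w$ for all $r$. The means $A_r$ reproduce harmonic functions, so the usual minimum principle argument shows that $w$ is superharmonic. ∎

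**The bound $\sigma(f)\le\operatorname{dist}(f,H^\infty)$.** For $\phi\in H^\infty$, apply Lemma 7 with $w=\pm\operatorname{Re}(f-\phi)$ and $w=\pm\operatorname{Im}(f-\phi)$.

The remaining bound follows from the next lemma.

**Lemma 8.** *Let $u$ be real and harmonic with $\|u\|_*<\infty$. Let $w$ be superharmonic with $\|w\|_*\le\varepsilon$ and $|w-u|\le L$. Then every Cantor measure $\mu$ on a box $I\subset\mathbb R$ satisfies*
$$\langle u,\mu\rangle-u_I\le2L+4\varepsilon+4\|u\|_*+10\,\varepsilon\operatorname{Ent}_I(\mu).$$

*Proof.* Lift $u$ and $w$ to the upper half-plane by $z=e^{2\pi i(x+iy)}$. The hyperbolic length element pulls back to $\pi/\sinh(2\pi y)$ times the Euclidean one. Hence $y|\nabla w|\le\varepsilon$ a.e. and $y|\nabla u|\le\|u\|_*$.

Let $\eta_\tau$ be a nonnegative radial mollifier supported in the disc of radius $\tau$. Put
$$W(x,y)=(w*\eta_\tau)(x,y+2\tau),\qquad U(x,y)=u(x,y+2\tau).$$
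These functions are smooth on $\{y\ge0\}$. Since mollification does not change $u$, they satisfy
$$\Delta W\le0,\qquad\Delta U=0,\qquad|W-U|\le L,\qquad y|\nabla W|\le\varepsilon,\qquad y|\nabla U|\le\|u\|_*.$$

For $I=[a,b)$ of length $\ell$, set $z_I=(a,\ell)$ and
$$m(y)=\frac1\ell\int_IW(x,y)\,dx,\qquad s_I=m(0)-\frac1\ell\int_0^\ell\!\!\int_Iy\,\Delta W\,dx\,dy.$$
Because $\Delta W\le0$,
$$s_I\ge\frac1\ell\int_IW(x,0)\,dx,\qquad s_I\ge\tfrac12(s_{I_+}+s_{I_-}).\tag{12}$$
Integration by parts gives
$$s_I=m(\ell)-\ell m'(\ell)-\frac1\ell\int_0^\ell y\,\big(W_x(b,y)-W_x(a,y)\big)\,dy.$$
The first term is within $\varepsilon$ of $W(z_I)$. The other two are at most $\varepsilon$ and $2\varepsilon$ in modulus. Hence
$$|s_I-W(z_I)|\le4\varepsilon.\tag{13}$$
Since $|W(z_{I_\pm})-W(z_I)|\le2\varepsilon$, it follows that $s_{I_\pm}\le s_I+10\varepsilon$. Together with (2) and (12), induction on the construction of $\mu$ gives
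$$\int W(x,0)\,d\mu(x)\le s_I+10\,\varepsilon\operatorname{Ent}_I(\mu).$$

The computation leading to (13), applied to the harmonic function $U$, gives
$$\Big|\frac1\ell\int_IU(x,0)\,dx-U(z_I)\Big|\le4\|u\|_*.$$
Combining the last two inequalities with (13) and $|W-U|\le L$, we get
$$\int U(x,0)\,d\mu(x)-\frac1\ell\int_IU(x,0)\,dx\le2L+4\varepsilon+4\|u\|_*+10\,\varepsilon\operatorname{Ent}_I(\mu).$$
The measure $\mu$ is a finite combination of uniform measures on intervals, so we may let $\tau\to0$. ∎

**The bound $\delta(f)\le15\,\sigma(f)$.** If (3) holds, Lemmas 7 and 8 apply to each of $\pm\operatorname{Re}f$ and $\pm\operatorname{Im}f$. They give $M(f,10\sqrt2\,\varepsilon)<\infty$, and the bound follows.

The three conditions in Theorem 2 say, respectively, that $\operatorname{dist}(f,H^\infty)=0$, that $\delta(f)=0$, and (by Lemma 7) that $\sigma(f)=0$. They are therefore equivalent. ∎

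## 5. Proof of Theorem 4

For $j\ge1$ choose $1$-periodic trigonometric polynomials $\chi_j$ with
$$0\le\chi_j\le1,\qquad\int_0^1\chi_j\le\tfrac12,\qquad\chi_j\ge1-2^{-j-1}\ \text{ on }[0,\tfrac18].$$
Fejér means of a suitable continuous function will do. Put $N_0=1$, and choose powers of two $N_k$ with
$$N_k\ge8^k\Big(N_{k-1}+\sum_{1\le j<k}N_j\deg\chi_j\Big).$$
Define
$$f_k(e^{2\pi ix})=e^{2\pi iN_kx}\prod_{1\le j<k}\chi_j(N_jx),\qquad f=\sum_{k\ge1}f_k.$$
Each $f_k$ is an analytic polynomial with $\|f_k\|_\infty\le1$ and spectrum in $[N_k/2,2N_k]$.

**$f$ belongs to BMOA.** Let $1\le m\le k$. The product $\prod_{m\le j<k}\chi_j(N_jx)$ has period $1/N_m$. By the choice of the $N_j$, its mean is the product of the means, which is at most $2^{m-k}$. Hence
$$\frac1{|I|}\int_I\sum_{k\ge m}|f_k(e^{2\pi ix})|\,dx\le4\qquad\text{whenever }|I|\ge1/N_m.\tag{14}$$
In particular, the series converges in $H^1$.

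Given an interval with $|I|<1$, choose $m$ with $1/N_m\le|I|<1/N_{m-1}$. By Bernstein's inequality, the oscillation of $\sum_{k<m}f_k$ on $I$ is at most $4\pi|I|\sum_{k<m}N_k\le C$. With (14), this gives $f\in\mathrm{BMOA}\subset\mathcal B$.

**$f$ satisfies (1).** Bernstein's inequality and Schwarz's lemma give $|f_k'(z)|\le2N_k|z|^{N_k/2-1}$. So for $|\zeta|=1$ and $0\le r<r'<1$,
$$|f(r'\zeta)-f(r\zeta)|\le4\sum_k\big(r'^{\,N_k/2}-r^{N_k/2}\big)\le C+4\,\#\Big\{k:\frac1{1-r}\le N_k\le\frac1{1-r'}\Big\}.$$
Here the terms with smaller $N_k$ were bounded by $N_k(1-r)$, and those with larger $N_k$ by $e^{-N_k(1-r')/2}$. Since $N_{k+1}/N_k\to\infty$ and $\log\frac{1-r}{1-r'}\le2\rho(r,r')$, the right side is at most $C_\varepsilon+\varepsilon\rho(r,r')$.

For general $z,w$, let $D=\max(1-|z|,\,1-|w|,\,|z-w|)$. Move both points radially to the circle of radius $\max(0,1-D)$. The two segments have total hyperbolic length at most $\rho(z,w)+C$, and their inner endpoints are at hyperbolic distance at most $C$. Since $f\in\mathcal B$, condition (1) follows.

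**$f$ is not in the closure.** Let $\mu_K$ be normalized Lebesgue measure on
$$E_K=\{x\in[0,1):\ N_jx\bmod1\in[0,\tfrac18)\ \text{ for }1\le j\le K\}.$$
This set is obtained by prescribing $3K$ binary digits. So $\mu_K$ is a Cantor measure on $[0,1)$ of entropy $3K$.

On $E_K$ we have $\operatorname{Re}f_k\ge\frac12\cos\frac\pi4>\frac13$ for $k\le K$. Also, $E_K$ is a disjoint union of intervals of length $1/(8N_K)\ge1/N_{K+1}$, so (14) controls the terms with $k>K$. Since $f_{[0,1)}=0$, we obtain
$$|\langle f,\mu_K\rangle-f_{[0,1)}|\ge K/3-4.$$
Thus $\delta(f)\ge\frac19$, and Theorem 2 gives $\operatorname{dist}(f,H^\infty)>0$. ∎
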